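\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{fact}[thm]{Fact}
\newtheorem{setup}[thm]{Setup}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{thm}

\def\Ext{\operatorname{Ext}}
\def\Tor{\operatorname{Tor}}
\def\Hom{\operatorname{Hom}}
\def\Pf{\operatorname{Pf}}
\def\Fitt{\operatorname{Fitt}}
\def\Coker{\operatorname{Coker}}
\def\Ker{\operatorname{Ker}}
\def\Im{\operatorname{Im}}
\def\grade{\operatorname{grade}}
\def\AGL{\operatorname{AGL}}
\def\GGL{\operatorname{GGL}}
\newcommand{\rmK}{\mathrm{K}}
\newcommand{\fka}{\mathfrak{a}}
\newcommand{\fkm}{\mathfrak{m}}
\newcommand{\fkn}{\mathfrak{n}}
\newcommand{\fkp}{\mathfrak{p}}
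\newcommand{\calC}{\mathcal{C}}
\newcommand{\tp}[1]{{}^t\!#1}

\title[Cohen-Macaulay rings of codimension three]{A structure theorem for generically Gorenstein Cohen-Macaulay rings of codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Pfaffian structure theorem of Buchsbaum and Eisenbud from Gorenstein rings to all generically Gorenstein, and in particular all reduced, Cohen-Macaulay rings of codimension three. We work with complete local rings over an algebraically closed field of characteristic not two. The defining ideal is given by an explicit formula in one alternating matrix and four commuting symmetric matrices. Almost Gorenstein rings of any dimension are the case where the symmetric matrices vanish at the closed point. We deduce that the versal base space of every reduced curve singularity in four-space is, up to smooth factors, a scheme of commuting symmetric quadruples. In characteristic zero we determine exactly when the curve is smoothable. In four-space, almost Gorenstein curves are always smoothable, while generalized Gorenstein curves need not be.
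\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to write down the equations of Cohen-Macaulay rings of codimension three, and to use them to describe deformations.

Two classical theorems are the models. Cohen-Macaulay rings of codimension two are defined by maximal minors, by Hilbert and Burch. Gorenstein rings of codimension three are defined by Pfaffians, by D.~A.~Buchsbaum and D.~Eisenbud \cite{BE}. It follows that curves in three-space and Gorenstein curves in four-space are unobstructed and smoothable (\cite{Sch, Kl}). For non-Gorenstein rings of codimension three, explicit equations are known in special classes. These include almost complete intersections \cite{BE}, certain rings of type two \cite{Br}, and rings whose Betti numbers correspond to Dynkin diagrams \cite{GNW}. The last result rests on J.~Weyman's generic rings \cite{W}, which are not Noetherian outside the Dynkin cases.

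Our starting point is the theory of almost Gorenstein rings (\cite{BF, GMP, GTT}). A Cohen-Macaulay local ring $(R,\fkm)$ with canonical module $\rmK_R$ is generically Gorenstein precisely when there is an exact sequence
\[
0 \to R \xrightarrow{\varphi} \rmK_R \to C \to 0. \tag{$*$}
\]
The ring $R$ is {\it almost Gorenstein} ($\AGL$) if $C$ can be chosen to be zero or an Ulrich module. S.~Goto and S.~Kumashiro \cite{GK} call $R$ {\it generalized Gorenstein} ($\GGL$) with respect to an $\fkm$-primary ideal $\fka$ if $C$ can be chosen to be Ulrich with respect to $\fka$, and $\rmK_R/\fka\rmK_R$ is free over $R/\fka$.

Goto and Kumashiro also extract equations from $(*)$. When $C$ is a direct sum of cyclic modules, they determine the last matrix in the resolution of $R$. When the summands are complete intersections, they show that the ideal of $R$ consists of $2\times2$ minors together with some further, unspecified elements (\cite[Theorem 6.2]{GK}). We show that in codimension three the sequence $(*)$ yields all the equations, with no hypothesis on $C$.

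In the rest of this section, $k$ is an algebraically closed field of characteristic not $2$, $d \ge 1$, $P=k[[t_1,\dots,t_{d-1}]]$, and $S=P[[x_1,\dots,x_4]]$.

\begin{defn}\label{idef}
Let $M=(M_1,\dots,M_4)$ be pairwise commuting symmetric $n\times n$ matrices over $P$ that are nilpotent modulo $\fkm_P$. Let $\theta$ be an alternating matrix over $S$ of odd size $N\ge 3n$. Put $X_j=x_j1_n-M_j$ and
\[
\Theta=\theta+\begin{pmatrix}
0&X_4^{-1}X_3&-X_4^{-1}X_2&0\\
-X_4^{-1}X_3&0&X_4^{-1}X_1&0\\
X_4^{-1}X_2&-X_4^{-1}X_1&0&0\\
0&0&0&0_{N-3n}
\end{pmatrix}.
\]
We denote by $I(M,\theta)$ the ideal generated by the elements $\det (X_4)\Pf_i(\Theta)$, $1\le i\le N$. Here $\Pf_i$ is the Pfaffian with the $i$th row and column deleted. These elements belong to $S$ (Lemma \ref{poly}).
\end{defn}

\begin{thm}[Corollaries \ref{reg} and \ref{agl}]\label{A}
Let $I$ be an ideal of height three in a power series ring over $k$ in $d+3$ variables, and let $R$ be the quotient ring. The following conditions are equivalent.
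\begin{enumerate}[{\rm (1)}]
\item $R$ is Cohen-Macaulay and generically Gorenstein.
\item After a linear change of the variables, $I=I(M,\theta)$ for some $M$ and $\theta$.
\end{enumerate}
Moreover, $R$ is an $\AGL$ ring if and only if {\rm (2)} holds with $M\equiv0$ modulo $\fkm_P$.
\end{thm}

The matrices $M_j$ describe multiplication by $x_j$ on $C$, and $n=0$ gives the theorem of Buchsbaum and Eisenbud. The entries of $\theta$ satisfy no equations, so the only equations on the data are $[M_i,M_j]=0$. We prove the structure theorem over an arbitrary complete local base $P$ (Theorem \ref{main}). It therefore applies to flat families, and shows in every dimension that these commutators carry all obstructions to deforming $R$ (Proposition \ref{lift}).

For curves this gives a complete answer. Let $\calC_n$ be the affine scheme of quadruples of commuting symmetric $n\times n$ matrices. Let $\calC_n^0$ be the closure of the set of quadruples that are orthogonally conjugate to diagonal ones.

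\begin{thm}[Theorems \ref{versal} and \ref{smooth}]\label{B}
Let $R=k[[x_1,\dots,x_4]]/I$ be reduced of dimension one. Choose any sequence $(*)$ and set $n=\ell_R(C)$. In a suitable basis of $C$, the variables act by a quadruple $M\in\calC_n$, and the following assertions hold.
\begin{enumerate}[{\rm (1)}]
\item The base of the miniversal deformation of $R$ and the formal germ of $\calC_n$ at $M$ are isomorphic up to smooth factors.
\item If $\operatorname{char}k=0$, then $R$ is smoothable if and only if $M\in\calC_n^0$.
\end{enumerate}
\end{thm}

In characteristic zero every nilpotent point of $\calC_n$ comes from a reduced curve (Proposition \ref{exist}), so the commutator equations cannot be removed. For the rings studied in \cite{GK} we obtain the following.

\begin{thm}[Corollaries \ref{aglcurve} and \ref{gglcurve}]\label{C}
Suppose that $\operatorname{char}k=0$, and consider reduced one-dimensional quotients of $k[[x_1,\dots,x_4]]$.
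\begin{enumerate}[{\rm (1)}]
\item Every $\AGL$ ring is smoothable. Up to smooth factors its versal base depends only on its type $r$, and is the vertex of the cone $\calC_{r-1}$. It is unobstructed if and only if $r\le2$.
\item A $\GGL$ ring $R$ of type two with respect to $\fka$ is smoothable if and only if $R/\fka$ is. Some of these rings are not smoothable.
\end{enumerate}
\end{thm}

The method needs an embedding $R\to\rmK_R$. Thus it says nothing about non-Gorenstein Artinian rings. Characteristic two is also not covered.

Several ideas in the proof come from elsewhere. D.~Eisenbud, S.~Popescu, and C.~Walter \cite{EPW} describe subcanonical subschemes of codimension three as degeneracy loci of two Lagrangian subbundles. Here one of the two Lagrangians is a third syzygy module of $C$, which is not free along the support of $C$. Quadratic forms on the middle term of a self-dual resolution of length four are used for Gorenstein ideals in \cite{Re, CLW}, and our Pfaffians are analogues of the spinor coordinates there. The symmetric mapping cone in Section \ref{s4} is an instance of the boundary construction in algebraic surgery \cite{Ra}. Lemma \ref{gen} is the alternating version of the generating functions of symplectic geometry. The use of commuting matrices to study deformations of modules of finite length is classical; see \cite{JS}.

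Section \ref{s2} collects the linear algebra. In Section \ref{s3} we resolve the ideals $I(M,\theta)$, and in Section \ref{s4} we prove the structure theorem. Deformations are treated in Section \ref{s5}, and $\AGL$ and $\GGL$ curves in Section \ref{s6}.

\begin{conv}
Rings are commutative and Noetherian, and free modules have finite rank. Throughout, $k$ is an algebraically closed field of characteristic not $2$. We write $\fkm_A$ for the maximal ideal of a local ring $A$, $\tp{B}$ for the transpose of a matrix $B$, and $(-)^*=\Hom_S(-,S)$. If $I$ is a perfect ideal of grade three in $S$ and $R=S/I$, we put $\rmK_R=\Ext^3_S(R,S)$. A {\it Lagrangian} in a free module with a unimodular symmetric form is a direct summand equal to its own orthogonal. As $2$ is invertible, every Lagrangian has a Lagrangian complement. Empty determinants and Pfaffians are $1$.
\end{conv}

\section{Preliminaries}\label{s2}

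\begin{setup}\label{setup}
In Sections \ref{s2}--\ref{s4}, $P$ is any complete local ring with residue field $k$, and $S=P[[x_1,\dots,x_4]]$.
\end{setup}

\subsection{Commuting quadruples}
A {\it quadruple} is a sequence $M=(M_1,\dots,M_4)$ of pairwise commuting $n\times n$ matrices over $P$. It is {\it symmetric} if every $M_j$ is symmetric. It is {\it residually nilpotent} if every $M_j$ is nilpotent modulo $\fkm_P$. Let $C(M)$ denote $P^n$ with $x_j$ acting by $M_j$. Two such modules are isomorphic if and only if the quadruples are conjugate under $\mathrm{GL}_n(P)$.

\begin{lem}\label{root}
The following assertions hold.
\begin{enumerate}[{\rm (1)}]
\item Every $b\in\mathrm{GL}_n(P)$ has a square root $w\in P[b]$.
\item If in addition $b$ is symmetric and $bM_j=\tp{M_j}b$ for all $j$, then $wMw^{-1}$ is symmetric. It equals $M$ if $M$ is symmetric.
\item Conjugate symmetric quadruples are conjugate by an orthogonal matrix.
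\end{enumerate}
\end{lem}

\begin{proof}
(1): The ring $P[b]$ is a product of complete local rings with residue field $k$, and $b$ is a unit in it. Apply Hensel's lemma.

(2): The matrix $w$ is symmetric, so the transpose of $wM_jw^{-1}$ is $w^{-1}bM_jb^{-1}w=wM_jw^{-1}$. If $M$ is symmetric, then $b$ commutes with each $M_j$, and hence so does $w$.

(3): Suppose $gM_j=M_j'g$. Transposing, we find that $\tp{g}g$ commutes with each $M_j$. Take a square root $w$ of $\tp{g}g$ as in (1). Then $gw^{-1}$ is orthogonal and conjugates $M$ to $M'$.
\end{proof}

\subsection{Symmetric complexes}
A {\it symmetric complex} is a bounded complex $\Gamma$ of free $S$-modules with a unimodular symmetric form on $\bigoplus_i\Gamma_i$. We require that the form pair $\Gamma_i$ only with $\Gamma_{4-i}$, and that $\langle\partial a,b\rangle=\langle a,\partial b\rangle$. No signs are used in this definition. The adjoint of a map $f$ is written $f^\dagger$. Adjoints of chain maps are chain maps, and adjoints of homotopies are homotopies.

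If $T$ is an exact symmetric complex, then it is split exact. Hence $\partial T_3=\Ker(\partial|_{T_2})=(\partial T_3)^\perp$ is a Lagrangian in $T_2$.

Let $M$ be a residually nilpotent quadruple. Put $X_j=x_j1_n-M_j$ and $\delta_j=\det X_j$. Division by $X_4$ identifies $S^n/X_4S^n$ with $P[[x_1,x_2,x_3]]^n$. Repeating this, we see that the commuting operators $X_j$ form a regular sequence on $S^n$, in any order, with quotient $C(M)$. For $n>0$, each $\delta_j$ is a distinguished polynomial in $x_j$, so the $\delta_j$ form an $S$-regular sequence. Set
\[
\xi=\begin{pmatrix}X_1\\X_2\\X_3\end{pmatrix},\quad
\Xi=\begin{pmatrix}0&X_3&-X_2\\-X_3&0&X_1\\X_2&-X_1&0\end{pmatrix},\quad
\rho=\begin{pmatrix}X_1&X_2&X_3\end{pmatrix},
\]
and $Y=\operatorname{diag}(X_4,X_4,X_4)$. The Koszul complex of $X_1,\dots,X_4$ is a free resolution of $C(M)$. We write it as
\[
G(M):\quad 0\to S^n\xrightarrow{g_4}S^{3n}\oplus S^n\xrightarrow{g_3}S^{3n}\oplus S^{3n}\xrightarrow{g_2}S^{3n}\oplus S^n\xrightarrow{g_1}S^n\to0,
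\]
where
\begin{align*}
g_4(z)&=(\xi z,-X_4z), & g_3(w,v)&=(Yw+\xi v,\ \Xi w),\\
g_1(w,v)&=\rho w-X_4v, & g_2(u,\eta)&=(Y\eta-\Xi u,\ \rho\eta).
\end{align*}
We pair degrees $0,4$ and degrees $1,3$ by the dot product. In degree $2$ we use the form $\langle(u,\eta),(u',\eta')\rangle=\tp{u}\eta'+\tp{\eta}u'$. The differentials of $G(M)$ are then adjoint to those of $G(\tp{M})$. In particular, $G(M)$ is a symmetric complex when $M$ is symmetric.

A matrix $b$ over $P$ with $bM_j=M_j'b$ acts blockwise as a chain map $G(b):G(M)\to G(M')$, and $G(b)^\dagger=G(\tp{b})$.

\section{The ideals $I(M,\theta)$}\label{s3}

\begin{setup}\label{setup3}
Let $M$ be a residually nilpotent symmetric quadruple of size $n$, and let $N=3n+p$ with $p\ge0$. We enlarge $\xi$ to an $N\times n$ matrix and $\Xi$ to an $N\times N$ matrix by adding zeros, and replace $Y$ by $\operatorname{diag}(Y,1_p)$. Put $\delta=\delta_4$ and $\Theta_0=Y^{-1}\Xi$. This is an alternating matrix over $S[1/\delta]$. For an alternating $N\times N$ matrix $\theta$ over $S$, put $\Theta=\theta+\Theta_0$ and
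\[
L=\{u\in S^N\mid\Theta u\in S^N\}=\{u\in S^N\mid\Theta_0u\in S^N\}.
\]
\end{setup}

\begin{lem}\label{L}
The following assertions hold.
\begin{enumerate}[{\rm (1)}]
\item There is an exact sequence
\[
0\to S^n\xrightarrow{\binom{\xi}{-X_4}}S^N\oplus S^n\xrightarrow{(Y\ \xi)}L\to0.
\]
\item $\Ext^1_S(L,S)\cong C(M)$. Every element of $L^*$ has the form $u\mapsto\tp{\lambda}u+\tp{\lambda'}\Theta_0u$ with $\lambda,\lambda'\in S^N$.
\item The determinant of any $N$ elements of $L$ belongs to $\delta^2S$.
\end{enumerate}
\end{lem}

\begin{proof}
The case $n=0$ is trivial, so let $n>0$.

(1), (2): The last $p$ coordinates form a free summand of $L$ on which $\Theta_0$ vanishes. So we may assume $p=0$. Then $u\in L$ means that $\Xi u\in YS^{3n}$. The Koszul complex of $X_1,X_2,X_3$ on $S^n/X_4S^n$ is acyclic, and hence $L=YS^{3n}+\xi S^n$. Since $\Theta_0(Yw+\xi v)=\Xi w$, we get
\begin{equation}\label{graph}
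\Im g_3=\{(u,\Theta_0u)\mid u\in L\}\cong L.
\end{equation}
This proves (1). As $G(M)$ is its own dual, $\Ext^1_S(L,S)\cong\Coker g_1=C(M)$. Exactness of $G(M)$ in degree $1$ says that every linear form on $\Im g_3$ extends to $G(M)_2$. This proves (2).

(3): After inverting $\delta_3$, the module $L$ is generated by the columns of the matrix obtained from $Y$ by replacing its third block column with $\xi$. That matrix has determinant $\delta^2\delta_3$. Now use $\delta^2S[1/\delta_3]\cap S=\delta^2S$.
\end{proof}

\begin{lem}\label{poly}
For every principal submatrix $\Theta_J$ of even size, $\delta\Pf(\Theta_J)\in S$.
\end{lem}

\begin{proof}
We have the expansion
\begin{equation}\label{sum}
\Pf(\Theta_J)=\sum_{J'\subseteq J}\pm\Pf(\theta_{J\setminus J'})\Pf((\Theta_0)_{J'}).
\end{equation}
So we may assume that $\theta=0$, $p=0$, and $n>0$. Put $W=X_4^{-1}X_3$. The $X_j$ are symmetric and commute, whence
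\[
\Theta_0=\tp{B}\begin{pmatrix}0&W\\-W&0\end{pmatrix}B,\qquad
B=\begin{pmatrix}1&0&-X_3^{-1}X_1\\0&1&-X_3^{-1}X_2\end{pmatrix}.
\]
By the minor summation formula for Pfaffians, $\Pf((\Theta_0)_J)$ is an $S[1/\delta_3]$-linear combination of minors of $W$. Hence it is such a combination of minors of $X_4^{-1}$. By Jacobi's identity, $\delta$ times a minor of $X_4^{-1}$ is a minor of $X_4$ up to sign. Therefore $\delta\Pf((\Theta_0)_J)\in S[1/\delta_3]\cap S[1/\delta]=S$.
\end{proof}

For the rest of this section $N$ is odd. Let $\pi\in S^N$ be the column with entries $\pi_i=(-1)^{i+1}\delta\Pf_i(\Theta)$, and put $I(M,\theta)=(\pi_1,\dots,\pi_N)$.

\begin{lem}\label{rel}
Let $e_1,\dots,e_N$ be the standard basis of $S^N$.
\begin{enumerate}[{\rm (1)}]
\item $\Theta\pi=0$. In particular, $\pi\in L$.
\item For $i\ne j$ there is $u_{ij}\in L$ with $\Theta u_{ij}=\pi_ie_j-\pi_je_i$.
\item $\Fitt_1(S^N/\Theta L)\subseteq I(M,\theta)$.
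\end{enumerate}
\end{lem}

\begin{proof}
The row expansion of Pfaffians (see \cite[Section 2]{BE}) gives (1). It also gives the identity in (2), for a vector $u_{ij}$ whose entries are $0$ or $\pm\delta\Pf(\Theta_J)$ with $|J|=N-3$. By Lemma \ref{poly} we have $u_{ij}\in S^N$, and so $u_{ij}\in L$.

(3): Let $u_1,\dots,u_{N-1}\in L$. By Cayley's identity, the minor of $\Theta$ omitting row $i$ and column $j$ is $\Pf_i(\Theta)\Pf_j(\Theta)$. By the Cauchy-Binet formula, the minor of $(\Theta u_1,\dots,\Theta u_{N-1})$ omitting row $i$ is therefore
\[
\pm\pi_i\,\delta^{-2}\det(\pi,u_1,\dots,u_{N-1}).
\]
This lies in $\pi_iS$ by Lemma \ref{L}(3).
\end{proof}

\begin{prop}\label{res}
Suppose that $I=I(M,\theta)$ is a proper ideal of grade at least three, and put $R=S/I$. Then
\begin{equation}\label{cx}
0\to S\xrightarrow{\pi}L\xrightarrow{\Theta}S^N\xrightarrow{\tp{\pi}}S\to R\to0
\end{equation}
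is exact, and $I$ is perfect of grade three. Moreover, there is an exact sequence $0\to R\to\rmK_R\to C(M)\to0$.
\end{prop}

\begin{proof}
Choose a preimage of $\pi$ in $S^N\oplus S^n$, and replace $L$ by its resolution from Lemma \ref{L}(1). We obtain a free complex
\begin{equation}\label{free}
0\to S^n\oplus S\to S^N\oplus S^n\xrightarrow{(\theta Y+\Xi\ \ \theta\xi)}S^N\to S.
\end{equation}
It is acyclic if and only if \eqref{cx} is exact. By the acyclicity lemma, it is enough to check this at primes $\fkp$ with $\operatorname{depth}S_\fkp\le2$. At such a prime some $\pi_i$ is a unit. Then $\Ker\tp{\pi}$ is generated by the vectors $\pi_ie_j-\pi_je_i=\Theta u_{ij}$. If $\Theta u=0$, then $0=\tp{u}\Theta u_{ij}=\pi_iu_j-\pi_ju_i$ for all $j$, so $u$ is a multiple of $\pi$. The first map is clearly injective. Hence \eqref{cx} is exact and $I$ is perfect of grade three.

Now $\rmK_R\cong\Ext^1_S(L/S\pi,S)$, so we have an exact sequence
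\[
L^*\to S\to\rmK_R\to\Ext^1_S(L,S)\to0,
\]
whose first map is evaluation at $\pi$. Since $\Theta_0\pi=-\theta\pi$, Lemma \ref{L}(2) shows that the image of this map is $I$ and that the last module is $C(M)$.
\end{proof}

\begin{ex}
Take $n=1$, $M=0$, and $N=5$. Let the nonzero entries of $\theta$ above the diagonal be $\theta_{j4}=y_j$ and $\theta_{j5}=z_j$ for $j\le3$, and $\theta_{45}=a$. In vector notation with $x=(x_1,x_2,x_3)$, the ideal $I(M,\theta)$ is generated by $x\cdot y$, $x\cdot z$, and the three entries of $ax-x_4(y\times z)$. Compare the five-generated ideals of type two in \cite{Br}.
\end{ex}

\section{The structure theorem}\label{s4}

\begin{thm}\label{main}
Assume Setup \ref{setup}. Let $I$ be a perfect ideal of grade three in $S$, and put $R=S/I$. Let $0\to R\xrightarrow{\varphi}\rmK_R\to C\to0$ be an exact sequence in which $C$ is free of finite rank over $P$. Then the following assertions hold.
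\begin{enumerate}[{\rm (1)}]
\item $C\cong C(M)$ for some residually nilpotent symmetric quadruple $M$.
\item For every such $M$ there is an alternating matrix $\theta$ over $S$, of odd size, with $I=I(M,\theta)$.
\end{enumerate}
\end{thm}

We will compare two symmetric resolutions of $C$. One is $G(M)$. The other is built from the resolution of $R$, and contains a Lagrangian from which $I$ can be recovered. The next lemma turns such a Lagrangian into an alternating matrix.

\begin{lem}\label{gen}
In Setup \ref{setup3}, with $N$ of either parity, put $U=S^N$. Let $\Lambda$ be a Lagrangian in the hyperbolic module $U\oplus U^*$. Then there are $N'\ge N$ and an alternating $N'\times N'$ matrix $\theta$ over $S$ such that
\[
\frac{U\oplus U^*}{\Lambda+\{(u,\Theta_0u)\mid u\in L\}}\cong S^{N'}/\Theta L',
\]
where $\Theta$ and $L'$ are associated with $M$, $N'$, and $\theta$.
\end{lem}

\begin{proof}
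We first partition the standard basis, writing $U=U_1\oplus U_2$, so that the projection $\Lambda\to U_1\oplus U_2^*$ is an isomorphism. It suffices to do this over $k$. There, let $V$ be the image of $\Lambda$ in $U$, and choose the partition so that $V$ projects isomorphically to $U_1$. Then $\Lambda\cap U^*$ is the annihilator of $V$, and it projects isomorphically to $U_2^*$.

Consequently $\Lambda$ is the kernel of a surjection
\[
q:U\oplus U^*\to U_1^*\oplus U_2,\qquad q(u,\eta)=(\eta_1,u_2)+\sigma(u_1,\eta_2),
\]
for some $\sigma=(\sigma_1,\sigma_2):U_1\oplus U_2^*\to U_1^*\oplus U_2$. The map $\sigma$ is alternating because $\Lambda$ is isotropic. The left side of the assertion is thus the cokernel of $u\mapsto q(u,\Theta_0u)$ on $L$.

Put $S^{N'}=U_1\oplus U_2\oplus U_2^*$, and define an alternating map to its dual by
\[
\theta(u_1,u_2,y)=(\sigma_1(u_1,y),\ -y,\ u_2+\sigma_2(u_1,y)).
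\]
Then $L'=L\oplus U_2^*$ and
\[
\Theta(u,y)=\bigl((\Theta_0u)_1+\sigma_1(u_1,y),\ (\Theta_0u)_2-y,\ u_2+\sigma_2(u_1,y)\bigr).
\]
The middle component maps $L'$ onto $U_2^*$, with kernel $\{(u,(\Theta_0u)_2)\mid u\in L\}$. On this kernel the other two components give $q(u,\Theta_0u)$. Hence the two cokernels are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\it Step 1: a symmetric resolution of $C$.}
Let $0\to F_3\xrightarrow{d_3}F_2\xrightarrow{d_2}F_1\xrightarrow{d_1}S$ be a free resolution $F$ of $R$. By \cite[Section 1]{BE}, it has a graded-commutative product satisfying the Leibniz rule. Since $F_4=0$, we have
\begin{equation}\label{leib}
u\cdot d_3z=d_1(u)z,\qquad d_2w\cdot w'+d_2w'\cdot w=0
\end{equation}
for $u\in F_1$, $w,w'\in F_2$, and $z\in F_3$.

Choose $\varepsilon\in F_3^*$ representing $\varphi(1)\in\rmK_R=\Coker d_3^*$. Define $\psi:F_2\to F_1^*$ by $\psi(w)(u)=\varepsilon(u\cdot w)$. Consider
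\[
\Gamma:\quad0\to F_3\xrightarrow{\partial_4}F_2\oplus S\xrightarrow{\partial_3}F_1\oplus F_1^*\xrightarrow{\partial_2}F_2^*\oplus S\xrightarrow{\partial_1}F_3^*\to0
\]
with the evaluation pairings, where
\begin{align*}
\partial_4(z)&=(d_3z,\ \varepsilon(z)), & \partial_3(w,a)&=(d_2w,\ \psi(w)-ad_1),\\
\partial_1(\mu,a)&=d_3^*\mu+a\varepsilon, & \partial_2(u,\lambda)&=(d_2^*\lambda+\psi^*u,\ -d_1u).
\end{align*}
Here $\partial_1=\partial_4^\dagger$ and $\partial_2=\partial_3^\dagger$. The first identity in \eqref{leib} gives $\partial_3\partial_4=0$, and hence $\partial_1\partial_2=0$. The second shows that $\Im\partial_3$ is isotropic, that is, $\partial_2\partial_3=0$. So $\Gamma$ is a symmetric complex.

Up to signs, $\Gamma$ contains $F^*$ as a subcomplex in degrees $0$ to $3$, with quotient $F$ in degrees $1$ to $4$. Their only homology modules are $\rmK_R$ and $R$, and the connecting map is $\pm\varphi$. Therefore $\Gamma$ is a free resolution of $C$. Note also that $F_1^*$ is a Lagrangian in $\Gamma_2$, and that
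\begin{equation}\label{getI}
\Gamma_2/(F_1^*+\partial\Gamma_3)\cong F_1/d_2F_2\cong I.
\end{equation}

{\it Step 2: a symmetric quadruple.}
A $P$-basis of $C$ gives $C\cong C(M)$ for a residually nilpotent quadruple $M$. Lift this isomorphism to a homotopy equivalence $f:G(M)\to\Gamma$. Then $f^\dagger f:G(M)\to G(\tp{M})$ is a homotopy equivalence. On $H_0$ it is given by a matrix $b\in\mathrm{GL}_n(P)$ with $bM_j=\tp{M_j}b$, so it is homotopic to $G(b)$. Being self-adjoint, it is also homotopic to $G(\tp{b})$. Hence $b=\tp{b}$.

Take a square root $w\in P[b]$. Replace $M$ by $wMw^{-1}$ and $f$ by $f\circ G(w^{-1})$. By Lemma \ref{root}(2), $M$ is now symmetric, and $f^\dagger f$ is homotopic to the identity. This proves (1). If $M$ was symmetric from the start, it has not changed. So it remains to prove (2) for this $M$. Write $G=G(M)$.

{\it Step 3: an isometry.}
The self-adjoint chain map $c=(1-f^\dagger f)/2$ is null-homotopic. Hence it factors as $G\xrightarrow{\alpha}E\xrightarrow{\beta}G$, where $E$ is the mapping cone of the identity of $G$. Let $E^\vee$ be the complex with $E^\vee_i=(E_{4-i})^*$ and the transposed differentials. Then $T=E\oplus E^\vee$, with the hyperbolic form, is an exact symmetric complex.

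Define a chain map $h:G\to T$ by $h(a)=(\alpha a,\langle a,\beta(-)\rangle)$. We have
\[
\langle ha,ha'\rangle=\langle a,ca'\rangle+\langle a',ca\rangle=\langle a,a'\rangle-\langle fa,fa'\rangle.
\]
So the quasi-isomorphism $(f,h):G\to\Gamma\perp T$ preserves the forms. Its image is an orthogonal summand. The orthogonal complement $T'$ is a subcomplex because $\partial$ is self-adjoint, and it is exact. We obtain an isometry of complexes
\[
\Gamma\perp T\cong G\perp T'.
\]

Let $H$ be the degree $2$ part of this complex, and let $Z\subseteq H$ be the module of boundaries. Choose a Lagrangian complement $Q$ of $\partial T_3$ in $T_2$. Then $\Lambda=F_1^*\oplus Q$ is a Lagrangian in $H$, and $H/(\Lambda+Z)\cong I$ by \eqref{getI}.

On the other side, write $T'_2=S^p\oplus(S^p)^*$ with $\partial T'_3=S^p$. Then $H=U\oplus U^*$ with $U=S^{3n+p}$, and $Z=\{(u,\Theta_0u)\mid u\in L\}$ by \eqref{graph}. Apply Lemma \ref{gen} and rename $N',L'$ as $N,L$. We get an alternating matrix $\theta$ with
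\[
S^N/\Theta L\cong I.
\]

{\it Step 4: the ideal.}
A minimal prime of $S$ contains neither $\delta$ nor $I$. Over its residue field the alternating matrix $\Theta$ therefore has corank one, so $N$ is odd.

The linear form $\tp{\pi}$ vanishes on $\Theta L$, and so induces a map $I\to S$. As $\grade I\ge2$, this map is multiplication by some $a\in S$. Thus $I(M,\theta)=aI$. By Lemma \ref{rel}(3), $aI\supseteq\Fitt_1(I)$. The radical of $\Fitt_1(I)$ contains $I$, because $I$ is locally free of rank one outside $V(I)$. Hence $aS$ contains an ideal of grade at least three. This forces $a$ to be a unit, and so $I=I(M,\theta)$.
\end{proof}

In the next two corollaries, $S$ is a power series ring over $k$ in $d+3\ge4$ variables, $I$ is an ideal of height three, and $R=S/I$. By {\it coordinates} we mean a linear change of variables to $t_1,\dots,t_{d-1},x_1,\dots,x_4$, and we then put $P=k[[t_1,\dots,t_{d-1}]]$.

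\begin{cor}\label{reg}
The ring $R$ is Cohen-Macaulay and generically Gorenstein if and only if $I=I(M,\theta)$ in some coordinates.
\end{cor}

\begin{proof}
Suppose that $R$ is Cohen-Macaulay and generically Gorenstein, and choose a sequence $(*)$. The module $C$ is zero or Cohen-Macaulay of dimension $d-1$ (\cite[Lemma 3.1]{GTT}). In the latter case, general linear forms $t_1,\dots,t_{d-1}$ are a system of parameters for $C$. So in both cases $C$ is finite and free over $P$, and Theorem \ref{main} applies. The converse follows from Proposition \ref{res}.
\end{proof}

\begin{cor}\label{agl}
The ring $R$ is an $\AGL$ ring if and only if $I=I(M,\theta)$ in some coordinates, with all entries of $M$ in $\fkm_P$.
\end{cor}

\begin{proof}
A Cohen-Macaulay module $C$ of dimension $d-1$ is Ulrich if and only if $\fkm C=(t_1,\dots,t_{d-1})C$ for some, equivalently for general, linear forms $t_i$. For $C=C(M)$ this equality says that $M\equiv0$ modulo $\fkm_P$. Now apply Theorem \ref{main} and Proposition \ref{res}.
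\end{proof}

\section{Deformations}\label{s5}

\subsection{Obstructions in arbitrary dimension}

\begin{setup}
Let $R=S/I$ be as in Corollary \ref{reg}. Fix a sequence $(*)$ and coordinates in which $C$ is finite and free over $P$. Let $A$ be a complete local $k$-algebra with residue field $k$. We put $P_A=A[[t_1,\dots,t_{d-1}]]$ and $S_A=P_A[[x_1,\dots,x_4]]$. A {\it deformation} of $R$ over $A$ is an $A$-flat quotient $R_A=S_A/I_A$ with $I_AS=I$. Every abstract deformation has this form, since the coordinates can be lifted.
\end{setup}

\begin{prop}\label{lift}
The following assertions hold.
\begin{enumerate}[{\rm (1)}]
\item Suppose $I=I(M,\theta)$. Let $M_A$ be a symmetric quadruple over $P_A$ lifting $M$, and let $\theta_A$ be an alternating matrix over $S_A$ lifting $\theta$. Then $I(M_A,\theta_A)$ defines a deformation of $R$.
\item Every deformation of $R$ is defined by an ideal $I(M_A,\theta_A)$ such that $C(M_A)\otimes_Ak\cong C$.
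\item Let $A'\to A$ be a surjection. The deformation defined by $I(M_A,\theta_A)$ lifts to $A'$ if and only if $M_A$ lifts to a symmetric quadruple over $P_{A'}$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the following consequence of the local flatness criterion (\cite[Theorem 22.5]{Mat}). A map of finite $A$-flat $S_A$-modules that is injective modulo $\fkm_A$ is injective and has $A$-flat cokernel.

(1): A regular sequence of length three in $I$ lifts to one in $I(M_A,\theta_A)$. So \eqref{free} is a resolution over $S_A$, and it stays acyclic modulo $\fkm_A$. Hence $\Tor_1^A(R_A,k)=0$, and $R_A$ is flat.

(2): By flatness, the minimal $S_A$-free resolution of $R_A$ reduces to that of $R$. So $I_A$ is perfect of grade three. The dual resolution is acyclic modulo $\fkm_A$. Hence $\rmK_{R_A}$ is $A$-flat, and its formation commutes with base change.

Lift $\varphi$ to $\varphi_A:R_A\to\rmK_{R_A}$. This map is injective, with $A$-flat cokernel $C_A$ lifting $C$. A lift of a $P$-basis of $C$ generates $C_A$ over $P_A$ by completeness, and is a basis by flatness. Now apply Theorem \ref{main} over $P_A$.

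(3): If $M_A$ lifts, then lift $\theta_A$ arbitrarily and use (1).

Conversely, let $R_{A'}$ lift $R_A$. Proposition \ref{res} gives an injection $R_A\to\rmK_{R_A}$ with cokernel $C(M_A)$. This cokernel is $A$-flat, so the map is injective modulo $\fkm_A$. As in (2), it lifts to an injection over $A'$ with $P_{A'}$-free cokernel. By Theorem \ref{main}(1), that cokernel is $C(M')$ for a symmetric quadruple $M'$.

The image of $M'$ over $P_A$ is conjugate to $M_A$. By Lemma \ref{root}(3), the conjugating matrix may be taken orthogonal. The orthogonal group is smooth, so this matrix lifts to an orthogonal matrix over $P_{A'}$. Conjugating $M'$ by it gives a symmetric lift of $M_A$.
\end{proof}

\subsection{Curves in four-space}
From now on $d=1$, so that $P=k$ and $S=k[[x_1,\dots,x_4]]$, and $R$ is reduced. Then $R$ has a miniversal deformation (\cite{Schl}), whose base ring we denote by $B$. By Theorem \ref{main}(1), $C\cong C(M)$ for a point $M\in\calC_n$, where $n=\ell_R(C)$. The scheme structure of $\calC_n$ is the one defined by the entries of the commutators $[M_i,M_j]$.

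\begin{thm}\label{versal}
There is an isomorphism $B[[y_1,\dots,y_a]]\cong\widehat{\mathcal O}_{\calC_n,M}[[z_1,\dots,z_b]]$ for some $a,b\ge0$.
\end{thm}

\begin{proof}
By Proposition \ref{lift}(2), the miniversal deformation is defined by an ideal $I(M_B,\theta_B)$. The reduction of $M_B$ is orthogonally conjugate to $M$. The orthogonal group acts on $\calC_n$, so we may assume that this reduction is $M$.

Let $v_1,\dots,v_b$ be minimal generators of $\fkm_B$. Write $\theta_B\equiv\theta+\sum_iv_i\theta_i$ modulo $\fkm_B^2$, with $\theta$ and $\theta_i$ alternating matrices over $S$. Put $D=\widehat{\mathcal O}_{\calC_n,M}[[z_1,\dots,z_b]]$, and let $M_D$ be the universal quadruple. By Proposition \ref{lift}(1), the ideal $I(M_D,\theta+\sum_iz_i\theta_i)$ defines a deformation over $D$. It is enough to show that this deformation is versal, for then $D$ is a power series ring over $B$.

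Every first-order deformation is induced by a map $\tau:B\to k[\epsilon]/(\epsilon^2)$. It is also induced from $D$, by $M_D\mapsto\tau(M_B)$ and $z_i\mapsto\tau(v_i)$. So the map from the tangent space of $D$ to $T^1_R$ is surjective.

Now let $A'\to A$ be a small extension of Artinian algebras, and let $\gamma:D\to A$ be a local homomorphism. Suppose that a lift $R_{A'}$ of the induced deformation is given. By Proposition \ref{lift}(3), $\gamma$ lifts to some $\gamma':D\to A'$. The space $T^1_R$ acts transitively on the isomorphism classes of lifts of the deformation. This is compatible with the action of the tangent space of $D$ on the lifts of $\gamma$. By the surjectivity just proved, we can adjust $\gamma'$ so that it induces $R_{A'}$. This is versality.
\end{proof}

For the rest of the paper, $\operatorname{char}k=0$. A curve singularity or an Artinian algebra is {\it smoothable} if it has a deformation over $k[[s]]$ that becomes regular on inverting $s$. We need two standard results.

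\begin{fact}\label{std}
\begin{enumerate}[{\rm (1)}]
\item (\cite{BE, Kl}) Gorenstein curve singularities and Artinian Gorenstein algebras of embedding codimension at most three are smoothable.
\item Suppose that a reduced curve singularity has a deformation over $k[[s]]$ whose geometric generic fiber has only smoothable singularities. Then it is smoothable. This follows from algebraization of the versal deformation (\cite{El}) and openness of versality (\cite{Ar}).
\end{enumerate}
\end{fact}

The set $\calC_n^0$ is irreducible, being the closure of the image of $\mathrm{SO}_n\times\mathbb A^{4n}$. In the next lemma $M$ need not be nilpotent, and $C(M)$ is regarded as a module over $k[x]=k[x_1,\dots,x_4]$.

\begin{lem}\label{cyc}
Let $M\in\calC_n$.
\begin{enumerate}[{\rm (1)}]
\item If $C(M)$ is a direct sum of smoothable Gorenstein quotient algebras of $k[x]$, then $M\in\calC_n^0$.
\item If $C(M)\cong k[x]/\fka$ and $M\in\calC_n^0$, then $k[x]/\fka$ is smoothable.
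\end{enumerate}
\end{lem}

\begin{proof}
(1): Let $E$ be a smoothing over $k[[s]]$ of one summand, of length $m$. Lift the images of the $x_j$ to $E$. As $E$ is Gorenstein, there is a linear form $\tau:E\to k[[s]]$ such that $(a,a')\mapsto\tau(aa')$ is unimodular. By Lemma \ref{root}(2), multiplication by the $x_j$ is given by a symmetric quadruple over $k[[s]]$. Over the algebraic closure of $k((s))$ this quadruple is diagonalizable, and orthogonally so by Lemma \ref{root}(3). Hence its special fiber lies in $\calC_m^0$.

The block sum of these special fibers lies in $\calC_n^0$. It is orthogonally conjugate to $M$, again by Lemma \ref{root}(3).

(2): A cyclic vector for $M$ remains cyclic on an open neighborhood of $M$ in $\calC_n^0$. This gives a flat family of quotients of $k[x]$ over an irreducible base. On its general member the $x_j$ are diagonalizable, so that member is reduced.
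\end{proof}

\begin{thm}\label{smooth}
The ring $R$ is smoothable if and only if $M\in\calC_n^0$.
\end{thm}

\begin{proof}
Put $A=k[[s]]$.

(only if part): Let $R_A$ be a smoothing. As in Proposition \ref{lift}(2), $\varphi$ lifts to an injection with cokernel $C(M_A)$, where $M_A$ is symmetric. Over the regular one-dimensional ring $R_A[1/s]$ the canonical module is invertible. So $C(M_A)[1/s]$ is isomorphic to an Artinian quotient ring of $R_A[1/s]$. Over the algebraic closure of $k((s))$, this quotient is a product of truncated polynomial rings in one variable. These are smoothable.

By Lemma \ref{cyc}(1), applied over that field, the generic fiber of $M_A$ lies in $\calC_n^0$. Hence so does its special fiber, which is orthogonally conjugate to $M$.

(if part): Choose an $A$-point $M_A$ of $\calC_n^0$ through $M$ whose fourth matrix has distinct eigenvalues. After a finite base change, $M_A$ is diagonalized by an orthogonal matrix over $k((s))$. Write $I=I(M,\theta)$. For an alternating matrix $\theta_1$ over $k$, let $R_A$ be the deformation defined by $I(M_A,\theta+s\theta_1)$.

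By Proposition \ref{res}, $R_A[1/s]$ is Gorenstein outside the support of $C(M_A)[1/s]$. This support consists of the $n$ joint eigenvalues of $M_A$. By Fact \ref{std}, it suffices to show that $R_A[1/s]$ is regular at these points when $\theta_1$ is general.

Let $q=(q_1,\dots,q_4)$ be one of them, and put $y_j=x_j-q_j$. The fourth coordinates of the $n$ points are distinct. So near $q$ the element $\delta$ is $y_4$ times a unit. After a change of basis over $k((s))$, the matrix $\Theta$ takes the form
\[
\Theta=\theta'+\frac1{y_4}\begin{pmatrix}0&y_3&-y_2&0\\-y_3&0&y_1&0\\y_2&-y_1&0&0\\0&0&0&0_{N-3}\end{pmatrix},
\]
where $\theta'$ is regular at $q$. By \eqref{sum}, the local equations of $R_A[1/s]$ are
\[
y_4\Pf_i(\Theta)=\sum_{j=1}^4\Phi_{ij}(\theta')y_j\qquad(1\le i\le N),
\]
where the $\Phi_{ij}$ are universal polynomials in the entries of $\theta'$.

Suppose that $\theta'$ is the block sum of $0_3$ and an invertible alternating matrix of the even size $N-3$. Then the equations generate $(y_1,y_2,y_3)$. So $(\Phi_{ij})$ has rank at least three on a nonempty open set of alternating matrices.

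The value $\theta'(q)$ depends on $\theta_1$ through an affine isomorphism over $k((s))$, and the matrices over $k$ are Zariski dense. Hence, for general $\theta_1$, the Jacobian matrix has rank at least three at each of the $n$ points. The ideal has height three, so $R_A[1/s]$ is regular there.
\end{proof}

\section{One-dimensional $\AGL$ and $\GGL$ rings}\label{s6}

We continue to assume that $S=k[[x_1,\dots,x_4]]$ and $\operatorname{char}k=0$, and put $\fkn=\fkm_S$. We first show that every nilpotent quadruple occurs.

\begin{prop}\label{exist}
Let $M\in\calC_n$ be nilpotent, and let $N=3n+p$ be odd with $p\ge2$. Let $\theta$ be a general alternating $N\times N$ matrix of forms of degree $m\ge1$. Then $I(M,\theta)\subseteq\fkn^m$, and $S/I(M,\theta)$ is reduced of dimension one.
\end{prop}

\begin{proof}
The Pfaffian $\Pf_i(\Theta)$ involves at least one of the last $p$ indices. So each nonzero term in \eqref{sum} contains an entry of $\theta$. By Lemma \ref{poly} we get $\pi_i\in\fkn^m$.

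Here $\delta_j=x_j^n$, and Lemmas \ref{L}--\ref{rel} hold over $k[x]$ with the same proofs. Let $V\subseteq\mathbb A^4$ be the scheme defined by the $\pi_i$. For a fixed point $q\ne0$, the value $\theta(q)$ runs through all alternating matrices as $\theta$ varies.

In the space of alternating matrices, the scheme defined by the submaximal Pfaffians has codimension $3$. It is smooth outside a set of codimension $10$. By generic smoothness, $V\cap\{x_4\ne0\}$ is a smooth curve or empty.

For any $q\ne0$ some $X_j(q)$ is invertible, so $G(M)$ is exact at $q$. Hence the image $Z_q$ of $(w,v)\mapsto(Yw+\xi v,\Xi w)$ at $q$ is a Lagrangian in $k^N\oplus k^N$. Put $\Lambda_q=\{(u,-\theta(q)u)\mid u\in k^N\}$. The cokernel of $(\theta Y+\Xi\ \ \theta\xi)$ at $q$ has dimension $\dim(Z_q\cap\Lambda_q)$.

The parity of the dimension of an intersection of Lagrangians is constant in connected families. Here it is odd, as one sees where $x_4\ne0$. So Lemma \ref{rel}(3) shows that $\dim(Z_q\cap\Lambda_q)\ge3$ whenever $q\in V$. This is a Schubert condition of codimension three on $\Lambda_q$, and the graphs $\Lambda_q$ fill an open subset of the orthogonal Grassmannian. Therefore $V\cap\{x_4=0\}$ is finite for general $\theta$.

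Thus $\dim V\le1$, and $S/I(M,\theta)$ is Cohen-Macaulay of dimension one by Proposition \ref{res}. It is generically reduced, and hence reduced.
\end{proof}

\begin{cor}\label{aglcurve}
Let $R=S/I$ be a reduced one-dimensional $\AGL$ ring of type $r$. Then $R$ is smoothable, and its versal base is the germ of $\calC_{r-1}$ at $0$, up to smooth factors. In particular, $R$ is unobstructed if and only if $r\le2$.
\end{cor}

\begin{proof}
There is a sequence $(*)$ with $C\cong k^{r-1}$ (\cite[Proposition 4.1]{GK}). So $M=0\in\calC_{r-1}^0$, and Theorems \ref{versal} and \ref{smooth} apply. The scheme $\calC_n$ is an affine space for $n\le1$. For $n\ge2$ it is defined by nonzero quadratic forms, and so is singular at $0$.
\end{proof}

\begin{ex}
(1) Let $r=3$, and write $M_j=\left(\begin{smallmatrix}c_j+a_j&b_j\\b_j&c_j-a_j\end{smallmatrix}\right)$. The commutators vanish if and only if $a_ib_j=a_jb_i$ for all $i,j$. So for every $\AGL$ curve of type three in four-space, the versal base is the cone over $\mathbb P^1\times\mathbb P^3$, up to smooth factors. For the four coordinate axes this base is known; see \cite{St}.

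(2) Let $n=r-1=2m$. Any two symmetric matrices with images in the same Lagrangian of $k^n$ have product zero. The resulting quadruples form a family of dimension $\binom m2+4\binom{m+1}2$. This exceeds $\dim\calC_n^0=\binom n2+4n$ once $m\ge12$. Every component of the cone $\calC_n$ contains $0$. So the versal base of an $\AGL$ curve of odd type $r\ge25$ in four-space is reducible. Such curves exist by the case $\fka=\fkn$ of the next result.
\end{ex}

\begin{cor}\label{gglcurve}
The following assertions hold.
\begin{enumerate}[{\rm (1)}]
\item Let $\fka$ be an $\fkn$-primary ideal such that $S/\fka$ is Gorenstein, and let $r\ge2$. Then there is a reduced one-dimensional ring $R=S/I$ of type $r$, with $I\subseteq\fka$, that is a $\GGL$ ring with respect to $\fka/I$.
\item Let $R$ be any ring as in {\rm (1)}. If $S/\fka$ is smoothable, then so is $R$. The converse holds when $r=2$.
\item There are reduced one-dimensional $\GGL$ rings of embedding dimension four and type two that are not smoothable.
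\end{enumerate}
\end{cor}

\begin{proof}
(1): As in the proof of Lemma \ref{cyc}, $(S/\fka)^{\oplus(r-1)}\cong C(M)$ for a symmetric quadruple $M$. Fix $N$ as in Proposition \ref{exist}. The module $L$ does not depend on $\theta$. By the Artin-Rees lemma, $\fkn^mS^N\cap L\subseteq\fka L$ for $m\gg0$. For such an $m$, take $\theta$ as in Proposition \ref{exist} and put $R=S/I(M,\theta)$.

Then $\pi\in\fka L$, so the preimage of $\pi$ used in \eqref{free} can be chosen with entries in $\fka$. Dualizing \eqref{free} and reducing modulo $\fka$, we get
\[
\rmK_R/\fka\rmK_R\cong C(M)\oplus S/\fka\cong(S/\fka)^{\oplus r}.
\]
By Proposition \ref{res}, $C(M)$ is the cokernel of an embedding $R\to\rmK_R$. In particular $I(M,\theta)\subseteq\fka$. This cokernel is free over $S/\fka$, so it is Ulrich with respect to $\fka R$. Hence $R$ is a $\GGL$ ring of type $r$.

(2): By \cite[Proposition 4.1]{GK}, there is a sequence $(*)$ with $C\cong(S/\fka)^{\oplus(r-1)}$. Apply Lemma \ref{cyc} and Theorem \ref{smooth}.

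(3): We use A.~Iarrobino's compressed algebras \cite{Ia}. The apolar algebra of a general polynomial of degree $9$ in four variables is a Gorenstein quotient of $S$ of length $140$. These quotients form a family of dimension $\binom{13}4-140=575$. The smoothable component of the Hilbert scheme has dimension $4\cdot140=560$. So a general member of the family is not smoothable, and (1) and (2) with $r=2$ give the result. The embedding dimension is four because $\fka\subseteq\fkn^2$.
\end{proof}

\end{document}
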